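\documentclass[11pt,reqno,oneside]{amsproc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\hor}{\mathrm{h}}

\title[Blow-up with two bounded vorticity components]{Blow-up for the Euler equations with two bounded components of the vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
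We show that the Beale--Kato--Majda criterion cannot be reduced to two
components of the vorticity in the class $C^{1,\alpha}$. For a small
$\alpha>0$, we construct finite-energy $C^{1,\alpha}$ solutions of the
unforced Euler equations, in $\RR^3$ or in a symmetric bounded domain with
prescribed motion, for which $\omega_1$ and $\omega_2$ remain continuous and
arbitrarily small up to a time $T$, while $\|\omega_3\|_{L^\infty}$ grows like
$(T-t)^{-1}$. In $\RR^3$, when $(\omega_1,\omega_2)$ is bounded, its
$L^1_tB^0_{\infty,q}$ norm controls the breakdown of all H\"older solutions if
and only if $q=1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

We study how many components of the vorticity are needed to detect a
singularity of the incompressible Euler equations
\begin{equation}\label{euler}
 \partial_tu+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0\qquad\text{in }\Omega_t .
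\end{equation}
Here $\Omega_t$ is either $\RR^3$ or a bounded domain with prescribed motion.
In the second case, $\Omega_t=\Xi(\Omega,t)$ for a smooth family $\Xi$ of
diffeomorphisms, and $u$ has the same normal velocity as $\partial\Omega_t$.
With $a=(\nabla\Xi)^{-1}$ and $\psi=\partial_t\Xi$, the field $v=u\circ\Xi$
then solves the Euler equations with variable coefficients,
\begin{equation}\label{variable}
 \partial_tv_i+(v_m-\psi_m)a_{km}\partial_kv_i+a_{ki}\partial_k(p\circ\Xi)=0,
 \qquad a_{ji}\partial_jv_i=0\qquad\text{in }\Omega,
\end{equation}
with $(v_k-\psi_k)a_{jk}n_j=0$ on $\partial\Omega$. The variable vorticity is
$\zeta=(\det\nabla\Xi)\,\omega\circ\Xi$, where $\omega=\curl u$.

By the theorem of Beale, Kato, and Majda \cite{BKM}, a solution can break down
at a time $T$ only if $\int_0^T\|\omega\|_{L^\infty}\,dt=\infty$. This holds
in Sobolev and in H\"older spaces \cite{BD}, in bounded domains \cite{F}, and
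with the weaker norms $\BMO$ and $\dot B^0_{\infty,\infty}$ \cite{KT,KOT}.
For \eqref{variable}, with more general $a$ and $\psi$, Ingimarson, Kukavica,
and Tuffaha \cite{IKT} obtained local existence in $H^r$, $r>2.5$, and showed
that $\int_0^T(\|v\|_{H^1}+\|\zeta\|_{\BMO})\,dt$ diverges at a breakdown in
$H^3$. Ingimarson \cite{I} extended their criterion to $r\in(2.5,3)$.

These criteria involve the full vorticity. However, flows whose horizontal
vorticity $\omega_\hor=(\omega_1,\omega_2)$ vanishes are essentially planar,
and planar flows are globally regular. One may thus expect $\omega_\hor$ alone
to control the breakdown. For the Navier--Stokes equations this is true
\cite{CC}, and $\omega_\hor\in L^1_t\BMO$ suffices \cite{KY}. For the Euler
equations, Chae \cite{C1} (see also \cite[Theorem~2.3]{C2}) proved that an
$H^r(\RR^3)$ solution continues past $T$ if
\[
 \int_0^T\|\omega_\hor\|_{\dot B^0_{\infty,1}}^2\,dt<\infty .
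\]
The norm here is slightly stronger than that of $L^\infty$. To our knowledge,
it has not been decided whether $L^\infty$ suffices in any class where the
Beale--Kato--Majda criterion holds.

We answer this question negatively in the H\"older class. Even a uniform,
arbitrarily small bound on $\omega_\hor$ does not prevent blow-up, and the
summability index $1$ in the Besov norm is sharp in the sense of
Theorem~\ref{T2}. The exponent $\alpha$ which we obtain is small. We do not
claim that our data belong to $H^r$ with $r>2.5$, and the question for such
data, in particular for smooth data, is not settled here.

Blow-up in $C^{1,\alpha}$ was discovered by Elgindi \cite{E}, and further
constructions appear in \cite{CMZ,S,Ch,BCh}. These flows are axisymmetric
without swirl, so the projection of their vorticity onto every plane is
unbounded. Singularities from smooth data are constructed in
\cite{CH,O,Z,ABC}; we are not aware of a bound on two vorticity components for
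any of them. The closest result to ours is due to Yang \cite{Y}, who found
solutions with bounded vorticity that break down in critical Besov spaces, and
who showed that the index $1$ is sharp in the criterion for those spaces. The
data in \cite{Y} lie in no space $C^{1,\alpha}$, and the Beale--Kato--Majda
criterion itself fails for them. In our class that criterion is valid, so the
vorticity has to blow up, and the difficulty is to confine its growth to one
fixed direction.

Several ideas are taken from earlier work. Bounded vorticity spread over $N$
scales can induce a strain of size $N$. This goes back to Bahouri and Chemin
\cite{BC} and is used in \cite{BL,EJ,KS,Y}. Building a singularity from nested
layers, each amplified by the nearly linear flow of the larger ones, is the
method of C\'ordoba, Mart\'inez-Zoroa, and Zheng \cite{CM,CMZ}.

Section~\ref{sec2} contains the statements. In Section~\ref{sec3}, we
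construct a planar flow with vorticity bounded by $1$ whose strain at the
origin is of size $N$ until a chosen time $t_*$ and is bounded independently
of $N$ shortly afterwards. The point is to prescribe the vorticity at the time
$t_*$ and to solve the equation in both time directions. In
Section~\ref{sec4}, we place this flow in a long, thin column and insert it
into a given three-dimensional solution.

In Section~\ref{sec5}, we insert infinitely many columns, in groups of three.
The first column of a group is weak and almost horizontal. Its strain turns
the second column to an almost vertical position and stretches it, so that
only the vertical vorticity becomes large. The strain of the second column
amplifies the following columns from an exponentially small size, which gives
the H\"older regularity of the data. The third column cancels the part of the
strain that would tilt the following columns. Without it, our bound on
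$\omega_\hor$ would grow by a constant factor with every group.

\section{Preliminaries and main results}\label{sec2}

Fix $T>0$. We assume that either $\Omega_t=\RR^3$, or
$\Omega_t=\Xi(\Omega,t)$, where $\Omega$ is a smooth bounded domain and $\Xi$
is smooth on $\overline\Omega\times[0,T]$. We also assume that each $\Omega_t$
contains the origin and is invariant under the three coordinate reflections. A
vector field $U$ is \emph{symmetric} under an orthogonal map $\mathcal R$ if
$U(\mathcal Rx)=\mathcal RU(x)$. Norms are taken over $\Omega_t$, and in
$\RR^3$ a smooth solution is understood to lie in $C([0,T];H^k)$ for all~$k$.

Let $\bar u$ be a smooth solution of \eqref{euler} on $[0,T]$ which is
symmetric under the three reflections, and let $\bar\omega=\curl\bar u$. In a
fixed domain, the main example is $\bar u=0$. The first theorem provides the
singular solutions.

\begin{theorem}\label{T1}
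Let $q\in(1,\infty)$. There exist $\alpha\in(0,1)$ and $C_*\ge1$ such that,
for every $\epsilon>0$, the system \eqref{euler} has a solution
$u\in C([0,T);C^{1,\alpha}\cap H^1)$ with the following properties.
\begin{enumerate}
\item[(i)] The field $u(0)-\bar u(0)$ is supported in $\{|x|\le\epsilon\}$ and
is smooth away from the origin.
\item[(ii)] The horizontal vorticity extends continuously to $t=T$, and
\[
 \sup_{0\le t<T}\bigl(\|\omega_\hor-\bar\omega_\hor\|_{L^\infty}
 +\|u-\bar u\|_{H^1}\bigr)\le\epsilon .
\]
\item[(iii)] For $t$ close to $T$, we have
$C_*^{-1}\le(T-t)\|\omega_3(t)\|_{L^\infty}\le C_*$.
\item[(iv)] If $\Omega_t=\RR^3$, then
$\int_0^T\|\omega_\hor\|_{B^0_{\infty,q}}\,dt<\infty$.
\end{enumerate}
\end{theorem}

If the bounded domains $\Omega_t$ have constant volume, we may take for
$\bar u$ the gradient of the harmonic function whose normal derivative is the
normal velocity of $\partial\Omega_t$. This gives the following statement
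for \eqref{variable}.

\begin{corollary}\label{C1}
Let $\Omega_t$ be as above, bounded and of constant volume. For some
$\alpha>0$ and every $\epsilon>0$, the system \eqref{variable} has a solution
$v\in C([0,T);C^{1,\alpha})\cap L^\infty([0,T);H^1)$ such that
$|\zeta_1|+|\zeta_2|\le\epsilon$ in $\Omega\times[0,T)$, while
$\|\zeta_3(t)\|_{L^\infty}\to\infty$ as $t\to T$.
\end{corollary}

The second theorem determines which Besov norms restore the criterion.

\begin{theorem}\label{T2}
For $q\in[1,\infty]$, the following assertion holds if and only if $q=1$. For
every $\alpha\in(0,1)$, every solution
$u\in C([0,T);C^{1,\alpha}\cap L^2)$ of \eqref{euler} in $\RR^3$ with
\[
 \sup_{0\le t<T}\|\omega_\hor\|_{L^\infty}
 +\int_0^T\|\omega_\hor\|_{B^0_{\infty,q}}\,dt<\infty
\]
remains bounded in $C^{1,\alpha}$ on $[0,T)$.
\end{theorem}

\begin{proof}[Proof, given Theorem~\ref{T1}]
For $q>1$, apply Theorem~\ref{T1} with $\bar u=0$, noting that the spaces
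$B^0_{\infty,q}$ increase with $q$. Let $q=1$. Since
$\Delta u_3=\partial_2\omega_1-\partial_1\omega_2$, we have
\[
 \|\nabla u_3\|_{L^\infty}
 \le C\|u\|_{L^2}+C\|\omega_\hor\|_{B^0_{\infty,1}},
\]
which is integrable in time. The derivative of $\omega_3$ along a trajectory
is $\omega\cdot\nabla u_3$, so $\omega$ is bounded by Gronwall's lemma. The
claim follows from the Beale--Kato--Majda criterion in
$C^{1,\alpha}\cap L^2$; see \cite{BD} or \cite[Lemma~3.2]{S}.
\end{proof}

In the rest of the paper, $C$ and $c$ are positive constants which depend only
on $T$, the domains, $\bar u$, and the number of derivatives being estimated.
The same holds for the constants implied by $O(\cdot)$ and $\simeq$. The
parameter $N$ is always sufficiently large. Matrices carry the operator norm,
and we set $M=1+\sup_t|\nabla\bar u(0,t)|$. Finally, $\chi\colon\RR\to[0,1]$
is smooth and even, with $\chi=1$ on $[-1/2,1/2]$ and $\chi=0$ outside
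$(-1,1)$.

\section{The planar flow}\label{sec3}

\subsection{Velocity estimates}
Let $Q=(0,\infty)^2$. Consider $\theta\in C_c^\infty(\RR^2)$ which is odd in
both variables, vanishes near the axes, and satisfies $0\le\theta\le1$ in $Q$.
Define
\[
 \phi=\Delta^{-1}\theta,\qquad W=(\partial_2\phi,-\partial_1\phi),\qquad
 K(Y)=\frac4\pi\frac{Y_1Y_2}{|Y|^4},\qquad
 \nu_r=\int_{Q\cap\{|Y|>r\}}K\theta\,dY,
\]
and $\nu=\nu_0$. Then $\nabla W(0)=\nu\diag(-1,1)$. The pointwise part of the
next lemma is a version of the key lemma of Kiselev and \v Sver\'ak \cite{KS}.
Near the axes, the remainders may be logarithmically large, and the integral
bound shows that this loss disappears on average.

\begin{lemma}\label{L1}
For $X\in Q$ and $i=1,2$, write $(-1)^iW_i(X)/X_i=\nu_{|X|}+B_i(X)$. Then
$|B_i(X)|\le C$ when $X_i\ge|X|/20$, and
\begin{equation}\label{average}
 \int_QK\theta\,|B_i|\,dX\le C\nu .
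\end{equation}
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat $i=1$. With $\tilde Y=(-Y_1,Y_2)$, the
Biot--Savart law gives $-W_1(X)/X_1=\int_Qk(X,Y)\theta(Y)\,dY$, where
\[
 k(X,Y)=\frac2\pi\left(\frac{Y_1(Y_2-X_2)}{|X-Y|^2|X-\tilde Y|^2}
 +\frac{Y_1(Y_2+X_2)}{|X+\tilde Y|^2|X+Y|^2}\right).
\]
For $|Y|\ge2|X|$, we have $|k(X,Y)-K(Y)|\le C|X||Y|^{-3}$, so this region
contributes $\nu_{2|X|}+O(1)=\nu_{|X|}+O(1)$. For all $X,Y\in Q$,
\[
 |k(X,Y)|\le\frac{CY_1}{|X-Y||X-\tilde Y|^2},\qquad
 |X-\tilde Y|\ge\max\{|X-Y|,X_1,Y_1\}.
\]
Hence, the region where $|Y|\le2|X|$ and $|X-\tilde Y|\ge|X|/20$ contributes
$O(1)$, and
\[
 |B_1(X)|\le C+C\int_{Q\cap\{|X-\tilde Y|<|X|/20\}}
 \frac{Y_1\theta(Y)\,dY}{|X-Y||X-\tilde Y|^2}.
\]
The last region is empty if $X_1\ge|X|/20$. In it,
$X_2\simeq Y_2\simeq|Y|\simeq|X|$, and thus
\[
 K(X)Y_1\le C\min\{X_1,Y_1\}\bigl(K(X)+K(Y)\bigr).
\]
The kernel $\min\{X_1,Y_1\}|X-Y|^{-1}|X-\tilde Y|^{-2}$ is symmetric in $X$
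and $Y$. Its integral in $Y$ is at most
$\int_{\RR^2}X_1|Z|^{-1}\max\{|Z|,X_1\}^{-2}\,dZ=4\pi$. This proves
\eqref{average}.
\end{proof}

\subsection{Switching off the strain}
Let $\theta_*$ be odd in both variables, with
\[
 \theta_*(X)=\chi(4X_1/X_2)\,\chi(X_2)\,\bigl(1-\chi(e^{4N}X_1)\bigr)
 \qquad\text{in }Q .
\]
In $Q$, it vanishes unless $X_1\le X_2/4$, and it equals $1$ if
$e^{-4N}\le X_1\le X_2/8$ and $X_2\le1/2$. Let $\nu_*=\nu_*(N)$ be the
corresponding value of $\nu$. Given $\lambda\in[0,1]$ and a time $t_*$, let
$\theta^\lambda$ solve
\begin{equation}\label{planar}
 \partial_t\theta^\lambda+V\cdot\nabla\theta^\lambda=0,\qquad
 V=\beta(t)(-X_1,X_2)+m(t)W^\lambda,\qquad
 \theta^\lambda(t_*)=\lambda\theta_*
\end{equation}
on $[0,T]$, where $\phi^\lambda$ and $W^\lambda$ correspond to
$\theta^\lambda$. The functions $\beta$ and $m>0$ are smooth and satisfy
\begin{equation}\label{betam}
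 \int_0^Tm\,dt\le\delta,\qquad\int_0^T|\beta|\,dt\le\frac N4,\qquad
 \beta\ge-2M,\qquad m+|\beta|\le e^{2N}.
\end{equation}

\begin{lemma}\label{L2}
There is a constant $\delta\in(0,\min\{1,T\})$ such that the following holds
under \eqref{betam}, for $t_*\in[T-\delta,T]$. The function $\theta^\lambda$
is supported in $\{e^{-5N}\le|X|\le e^N\}$, and
\begin{equation}\label{crude}
 \|\nabla W^\lambda\|_{L^\infty}\le CN,\qquad
 |\partial_t^l\partial_\lambda^i\nabla^k\phi^\lambda|
 \le e^{CN}(1+|X|)^{-2-k},\qquad l=0,1,\quad i,k\ge0 .
\end{equation}
For $\lambda=1$, we have $0<\nu\le CN$ and $\int_0^Tm\nu\,dt\le N/4$, as well
as
\begin{align}
 |\dot\nu|&\le C(|\beta|+m+m\nu)\nu &&\text{on }[0,T],\label{nudot}\\
 \nu(t)&\ge cN &&\text{on }[T-\delta,t_*],\label{on}\\
 \nu(t)&\le C\Bigl(\int_{t_*}^tm\,ds\Bigr)^{-1} &&\text{on }(t_*,T].\label{off}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: Rough bounds.}
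Let $\Gamma(t)=|\int_{t_*}^t\|\nabla V\|_{L^\infty}\,ds|$. Then
$\|\nabla\theta^\lambda\|_{L^\infty}\le Ce^{4N+\Gamma}$, and the support of
$\theta^\lambda$ lies in $\{|X|\le2e^\Gamma\}$. Since $|\theta^\lambda|\le1$,
the usual logarithmic estimate gives
$\|\nabla W^\lambda\|_{L^\infty}\le C(N+\Gamma)$. Hence,
$\Gamma\le N/4+C\delta(N+\Gamma)$. For small $\delta$, we obtain
$\Gamma\le N/2$, the first bound in \eqref{crude}, and $\int_0^T m\nu\le N/4$.
Since $V_i=0$ on $\{X_i=0\}$, each coordinate of a trajectory changes by at
most a factor $e^{N/2}$ between $t_*$ and $t$. This gives the statement on the
support.

The velocity satisfies
$\partial_tW+V\cdot\nabla W+\beta(-W_1,W_2)+\nabla p=0$. The standard energy
estimate yields $\|W\|_{H^k}\le e^{CN}e^{C\Gamma}\le e^{CN}$. For $i\ge1$, the
divergence-free field $W^{(i)}=\partial_\lambda^iW^\lambda$ solves
\[
 \partial_tW^{(i)}+V\cdot\nabla W^{(i)}+W^{(i)}\cdot\nabla V+\nabla p^{(i)}
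 =-m\sum_{0<j<i}\binom ijW^{(j)}\cdot\nabla W^{(i-j)}.
\]
In the $H^k$ energy estimate, $\|W^{(i)}\|_{H^k}$ is multiplied only by
$C\|\nabla V\|_{L^\infty}$. All other terms involve a smaller $i$, or the same
$i$ and a smaller $k$. By induction on $i$ and then on $k$, we get
$\|W^{(i)}\|_{H^k}\le e^{CN}$. Together with \eqref{planar}, this bounds each
spatial derivative of $\partial_t^l\partial_\lambda^i\theta^\lambda$ by
$e^{CN}$. These functions are supported in $\{|X|\le e^N\}$, and their moments
of orders $0$ and $1$ vanish by oddness. The second bound in \eqref{crude}
follows.

\emph{Step 2: Invariant sectors.}
Let $\lambda=1$. By Lemma~\ref{L1}, a trajectory in $Q$ satisfies
\[
 \frac d{dt}\log\frac{X_1}{X_2}=-2\beta-m\bigl(2\nu_{|X|}+B_1+B_2\bigr)
 \le4M+Cm
\]
whenever $1/16\le X_1/X_2\le1/2$. For small $\delta$, the integral of the
right side over $[T-\delta,T]$ is less than $\log2$. Thus, as time increases in
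this interval, $X_1/X_2$ cannot pass from $1/16$ to $1/8$, nor from $1/4$ to
$1/2$.

Let $t\in[T-\delta,t_*]$, and take $X\in Q$ with $1/32\le X_1/X_2\le1/16$ and
$e^{-2N}\le|X|\le e^{-N}$. At the time $t_*$, the trajectory through $(X,t)$
satisfies $e^{-4N}\le X_1\le X_2/8$ and $X_2\le1/2$. Therefore,
$\theta(X,t)=1$. Integrating $K$ over all such $X$ gives \eqref{on}. For
$t\ge t_*$, we conclude instead that $X_1\le X_2/2$ on the support of $\theta$
in $Q$.

\emph{Step 3: A Riccati inequality.}
We have $|X_i\partial_iK|\le CK$ for each $i$, and
$(-X_1,X_2)\cdot\nabla K=-4K(X_2^2-X_1^2)/|X|^2$. By \eqref{average},
\[
 \dot\nu=\int_Q\theta\,V\cdot\nabla K\,dX
 =-4\int_QK\theta\,\bigl(\beta+m\nu_{|X|}\bigr)
 \frac{X_2^2-X_1^2}{|X|^2}\,dX+O(m\nu),
\]
which implies \eqref{nudot}. For $t\ge t_*$, the quotient is at least $3/5$ on
the support of $\theta$. Since $\int_QK\theta\,\nu_{|X|}\,dX=\nu^2/2$, we get
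$\dot\nu\le-m\nu^2+C(1+m)\nu$. Equivalently,
$\frac d{dt}\nu^{-1}\ge m-C(1+m)\nu^{-1}$, and \eqref{off} follows.
\end{proof}

A decay of the strain similar to \eqref{off} occurs in the leading-order model
of Elgindi and Shikh Khalil \cite{ES}.

\section{Insertion of a column}\label{sec4}

\subsection{Energy estimates}
We need the classical energy estimate (cf.\ \cite{Te}) in a form which keeps
track of the lower-order terms.

\begin{lemma}\label{L3}
Let $U^{\rm a}$ be a smooth solution of \eqref{euler} with a force $f$ added
to the right side, and let $U^{\rm a}+\tilde u$ be a smooth solution without a
force. If $\tilde p$ is the difference of the pressures, then, for $j\ge1$,
\begin{equation}\label{energy}
\begin{split}
 \frac d{dt}\|\tilde u\|_{H^j}+\|\nabla\tilde p\|_{H^j}
 &\le C\bigl(1+\|U^{\rm a}\|_{C^1}+\|\tilde u\|_{C^1}\bigr)\|\tilde u\|_{H^j}\\
 &\quad+C\sum_{0\le i<j}\|U^{\rm a}\|_{C^{j+1-i}}\|\tilde u\|_{H^i}
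 +C\|f\|_{H^j},
\end{split}
\end{equation}
and each term on the left obeys this bound separately. The bound on the first
term also holds for $j=0$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{diff}
 \partial_t\tilde u+(U^{\rm a}+\tilde u)\cdot\nabla\tilde u
 +\tilde u\cdot\nabla U^{\rm a}+\nabla\tilde p=-f,
\end{equation}
and $\tilde u$ is tangent to $\partial\Omega_t$. Since $\Omega_t$ moves with
$U^{\rm a}+\tilde u$, the transport term produces no boundary integral. This
gives the case $j=0$. Next,
$-\Delta\tilde p=\tr((2\nabla U^{\rm a}+\nabla\tilde u)\nabla\tilde u)+\dv f$.
Let $\varphi(x,t)$ be a smooth defining function of $\partial\Omega_t$. Its
second material derivative vanishes on the boundary for both flows.
Subtracting the two identities, we find
\[
 \nabla\tilde p\cdot\nabla\varphi
 =2\tilde u\cdot\nabla\partial_t\varphi
 +(2U^{\rm a}+\tilde u)\cdot(\nabla^2\varphi)\tilde u-f\cdot\nabla\varphi
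 \qquad\text{on }\partial\Omega_t .
\]
The estimate for the Neumann problem, the Leibniz rule, and the Moser
inequality for the terms quadratic in $\tilde u$ give the bound on
$\nabla\tilde p$. We then differentiate \eqref{diff} up to $j$ times and
estimate the remaining terms in the same way.
\end{proof}

Taking $U^{\rm a}=\bar u$ and $f=0$, we see that every smooth solution $U$
satisfies
\begin{equation}\label{tame}
 \|(U-\bar u)(t)\|_{H^j}\le\|(U-\bar u)(0)\|_{H^j}
 \exp\Bigl(C\int_0^t(1+\|U\|_{C^1})\,ds\Bigr).
\end{equation}
For $r>2.5$, data in $H^r$ give a local solution in $H^r$ on an interval
determined by their norm; see \cite{K} for $\RR^3$ and \cite{IKT,I} for moving
domains. Hence, smooth data give a smooth solution, which is unique by
Lemma~\ref{L3} and exists as long as its $C^1$ norm is bounded.

\subsection{The perturbed solution}
We call a smooth solution $U$ on $[0,T]$ \emph{admissible} if it is symmetric
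under $x\mapsto-x$ and $x\mapsto(-x_1,x_2,x_3)$, and if $\curl U(0,t)=0$. Then
$U(0,t)=0$, and the matrix $\nabla U(0,t)$ is symmetric and leaves the plane
$\PP=\operatorname{span}\{e_2,e_3\}$ invariant. We denote its restriction to
$\PP$ by $S_U(t)$. A \emph{material vector} of $U$ is a solution
$y\colon[0,T]\to\PP$ of
\[
 \dot y=S_Uy .
\]
For $y\ne0$, let $\Pi_y$ be the orthogonal projection of $\PP$ onto the line
in $\PP$ perpendicular to $y$.

\begin{proposition}\label{P1}
There is a constant $C_0\ge1$ with the following property. Let $U$ be
admissible, with
\begin{equation}\label{hyp}
 \sup_t\|U-\bar u\|_{H^6}\le e^N,\qquad
 \int_0^T\|U\|_{C^1}\,dt\le\frac N4,\qquad S_U\ge-M .
\end{equation}
Let $y\neq0$ be a material vector of $U$ with $|y|\le N$ and
$\int_0^T|y|\,dt\le\delta$, and let $t_*\in[T-\delta,T]$. Then there is an
admissible $U'$ such that the following holds on $[0,T]$.
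\begin{enumerate}
\item[(a)] We have $S_{U'}=S_U+\sigma\Pi_y+E$, where
$|E|+|\dot E|\le e^{-3N}$ and
\begin{gather}
 0<\sigma\le CN|y|,\qquad\int_0^T\sigma\,dt\le\frac N4,\qquad
 |\dot\sigma|\le C(|S_U|+|y|+\sigma)\sigma,\label{sig1}\\
 \sigma\ge cN|y|\ \text{ on }[T-\delta,t_*],\qquad
 \sigma(t_*)=\nu_*|y(t_*)|,\qquad
 \sigma(t)\le\frac{C|y(t)|}{\int_{t_*}^t|y|\,ds}\ \text{ for }t>t_* .
 \label{sig2}
\end{gather}
\item[(b)] We have $|\curl(U'-U)-\Theta y|\le e^{-N}$, where the scalar
function $\Theta(\cdot,t)$ is supported in $\{e^{-C_0N}\le|x|\le e^{-N}\}$ and
$\max_x|\Theta(x,t)|=1$.
\item[(c)] The field $(U'-U)(0)$ is supported in $\{|x|\le e^{-N}\}$, and
\[
 \|U'-U\|_{H^1}\le e^{-N},\qquad
 \|U'-U\|_{C^1}\le CN|y|+e^{-N},\qquad
 \|U'-\bar u\|_{H^6}\le e^{C_0N}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: An infinite column.}
Let $A=\nabla U(0,t)$, $D_A=\partial_t+Ax\cdot\nabla$, and
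$n=(y/|y|)\times e_1\in\PP$. From $\dot y=Ay$ and the symmetry of $A$, we get
$\dot n+An=(n\cdot An)n$. Set
\[
 m=|y|,\qquad\beta=\tfrac12(n\cdot An-A_{11}),\qquad
 \rho(t)=\exp\Bigl(\frac12\int_0^t(n\cdot An+A_{11})\,ds\Bigr).
\]
Since $A_{11}=-\tr S_U$, the conditions \eqref{betam} hold. Let $\xi$ solve
$\dot\xi=-A\xi$ with $\xi(0)=y(0)/|y(0)|$, and introduce the coordinates
\[
 X=\rho^{-1}(x_1,x\cdot n),\qquad Z=\xi\cdot x .
\]
Then $D_AX=\beta(-X_1,X_2)$ and $D_AZ=0$. As $\xi\cdot y$ is constant, both the
linear map $x\mapsto(X,Z)$ and its inverse have norm at most $e^{CN}$. With the
solution of \eqref{planar}, define
\[
 w^\lambda=\curl\bigl(\rho^2\phi^\lambda(X,t)\,y\bigr)
 =\rho m\bigl(W_1^\lambda e_1+W_2^\lambda n\bigr).
\]
We have $\curl w^\lambda=-\theta^\lambda y$, $y\cdot\nabla w^\lambda=0$, and
$w^\lambda\cdot\nabla X=mW^\lambda$. For a divergence-free field $w$, put
$F(w)=D_Aw+Aw+w\cdot\nabla w$. Since $A$ is symmetric and trace-free,
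\begin{equation}\label{curlF}
 \curl F(w)=(D_A+w\cdot\nabla-A)\curl w-\curl w\cdot\nabla w .
\end{equation}
Thus, \eqref{planar} and $\dot y=Ay$ give $\curl F(w^\lambda)=0$. Moreover,
\[
 \nabla w^1(0,t)=\sigma\,(n\otimes n-e_1\otimes e_1),\qquad\sigma=m\nu ,
\]
and \eqref{sig1}--\eqref{sig2} follow from Lemma~\ref{L2}.

\emph{Step 2: Truncation.}
Let $0<\mu\le e^{-2N}$, to be chosen below. Until then, constants do not
depend on $\mu$. We taper the column by letting $\lambda$ vary slowly along
it, that is,
\[
 w=\curl\Bigl(\rho^2\chi(\mu|X|)\,\phi^{\chi(\mu Z)}(X,t)\,y\Bigr).
\]
Since $\phi^0=0$, this field is supported in $\{|X|,|Z|\le1/\mu\}$. It has the
two required symmetries and equals $w^1$ near the origin. Write $\OO$ for any
function supported in the same set whose spatial derivatives of each order are
bounded by $\mu e^{CN}(1+|X|)^{-2}$. A spatial derivative falling on
$\chi(\mu|X|)$ or $\chi(\mu Z)$ produces a factor $\mu$. Also,
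$\chi(\mu|X|)=1$ on the support of $\theta^\lambda$, and in the variables
$(X,Z,t)$ we have $D_A=\partial_t+\beta(-X_1,X_2)\cdot\nabla_X$. Therefore,
\eqref{crude} gives
\begin{equation}\label{wexp}
\begin{aligned}
 w&=\chi(\mu|X|)w^\lambda+\OO,&
 \nabla w&=\chi(\mu|X|)\nabla w^\lambda+\OO,\\
 \curl w&=-\theta^\lambda y+\OO,&\qquad
 (D_A,\nabla)\curl w&=-(D_A,\nabla)(\theta^\lambda y)+\OO,
\end{aligned}
\end{equation}
where $\lambda=\chi(\mu Z)$ is substituted after the differentiation. By
\eqref{curlF} and Step~1, we obtain $\curl F(w)=\OO$. The function
$(1+|X|)^{-2}$ belongs to $L^{6/5}(\RR^2)$, and $|Z|\le1/\mu$ on the support.
Hence, the divergence-free part $F_0=\curl(-\Delta)^{-1}\curl F(w)$ satisfies
\[
 \|F_0\|_{H^3(\RR^3)}\le C\|\curl F(w)\|_{L^{6/5}}+C\|\curl F(w)\|_{H^2}
 \le e^{CN}\mu^{1/6}.
\]

Let $\ell=\mu^3$ and $w_\ell=\ell w(\cdot/\ell)$. This field is supported in
$\{|x|\le e^{CN}\mu^2\}$, and so inside $\Omega_t$ for small $\mu$. The field
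$U^{\rm a}=U+w_\ell$ solves the Euler equations with the force
\[
 f=\ell\,\bigl(F_0+G\cdot\nabla w+w\cdot\nabla G\bigr)(\cdot/\ell),\qquad
 G(x)=\ell^{-1}U(\ell x)-Ax .
\]
Since $\|U\|_{C^4}\le Ce^N$, the derivatives of $G$ up to order four are at
most $e^{CN}\ell\mu^{-2}=e^{CN}\mu$ on the support of $w$. Also,
$\|w\|_{H^4}\le e^{CN}\mu^{-1/2}$. Consequently, for $0\le j\le3$,
\begin{equation}\label{fbound}
 \|f\|_{H^j}\le e^{CN}\mu^{1/6}\ell^{5/2-j},\qquad
 \|w_\ell\|_{C^1}\le CN|y|+e^{CN}\mu,\qquad
 \|U^{\rm a}\|_{C^{1+j}}\le e^{CN}\ell^{-j}.
\end{equation}

\emph{Step 3: The exact solution.}
Let $U'=U^{\rm a}+\tilde u$ be the solution of \eqref{euler} with
$\tilde u(0)=0$. Choose $\ell_1=\ell e^{-C_1N}$, with $C_1$ so large that
$\|U^{\rm a}\|_{C^{1+j}}\le\ell_1^{-j}$ for $j=1,2,3$, and set
$\mathcal E=\sum_{j=0}^3\ell_1^j\|\tilde u\|_{H^j}$. As long as
$\|\tilde u\|_{C^1}\le1$, Lemma~\ref{L3} gives
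\[
 \dot{\mathcal E}\le C(1+\|U^{\rm a}\|_{C^1})\mathcal E
 +e^{CN}\mu^{1/6}\ell^{5/2}.
\]
For $\mu\le e^{-CN}$, we have $\int_0^T\|U^{\rm a}\|_{C^1}\,dt\le CN$, and thus
$\mathcal E\le e^{CN}\mu^{1/6}\ell^{5/2}$. By Lemma~\ref{L3}, the same bound
holds for $\sum_{j=1}^3\ell_1^j\|\nabla\tilde p\|_{H^j}$. The inequality
$\|g\|_{C^1}\le C\ell_1^{-3/2}\|g\|_{H^1}+C\ell_1^{1/2}\|g\|_{H^3}$ now yields
\[
 \|\tilde u\|_{C^1}+\|\nabla\tilde p\|_{C^1}+\|f\|_{C^1}\le e^{CN}\mu^{1/6}.
\]
By uniqueness, $U'$ has the two symmetries. Since $U^{\rm a}$ and $\tilde u$
vanish at the origin, the gradient of \eqref{diff} there gives
$|\partial_t\nabla\tilde u(0,t)|\le e^{CN}\mu^{1/6}$.

Finally, take $\mu=e^{-C_2N}$, with $C_2$ so large that these bounds are below
$e^{-4N}$. By continuity, $U'$ exists on $[0,T]$. Its vorticity vanishes at the
origin initially, and hence for all times, so $U'$ is admissible. Statement (a)
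holds with $E=\nabla\tilde u(0,t)|_\PP$. Statement (b) follows from
\eqref{wexp}, with $\Theta$ equal to $-\theta^{\chi(\mu Z)}(X,t)$ evaluated at
$x/\ell$. The $H^6$ bound in (c) follows from \eqref{tame}, and the rest of (c)
from the estimates above.
\end{proof}

\section{Proof of the blow-up theorem}\label{sec5}

\subsection{Material vectors}
If $S_U\ge-M$, then every material vector satisfies
\begin{equation}\label{mono}
 |z(s)|\le C|z(t)|,\qquad0\le s\le t\le T .
\end{equation}
Let $d(U)$ and $D(U)$ be the minimum and the maximum of $|z(0)|/|z(T)|$ over
the nonzero material vectors of $U$. By Liouville's formula,
\begin{equation}\label{liouville}
 d(U)^2\le d(U)D(U)=\exp\Bigl(-\int_0^T\tr S_U\,dt\Bigr).
\end{equation}

\begin{lemma}\label{L4}
In the setting of Proposition~\ref{P1}, let $\Phi(t)=\int_0^t\sigma\,ds$, and
let $g$ be a material vector of $U$. The material vector $z'$ of $U'$ with
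$z'(0)=c_1y(0)+c_2g(0)$ satisfies
\begin{equation}\label{formula}
 \bigl|z'-\lambda y-c_2e^\Phi g\bigr|\le e^{-2N}|z'(0)|,\qquad
 \lambda(t)=c_1-c_2\int_0^t\sigma e^\Phi\,\frac{g\cdot y}{|y|^2}\,ds .
\end{equation}
Moreover,
\begin{equation}\label{Dbound}
 D(U')\le CN^2\frac{|y(0)|}{|y(T)|}+2e^{-\Phi(T)}D(U)\le CN^2D(U).
\end{equation}
\end{lemma}

\begin{proof}
Differentiation shows that $\lambda y+c_2e^\Phi g$ solves
$\dot z=(S_U+\sigma\Pi_y)z$. Since $\int_0^T(|S_U|+\sigma)\,dt\le N/2$ and
$|E|\le e^{-3N}$, Duhamel's formula gives \eqref{formula}.

For \eqref{Dbound}, choose $g$ so that $g(T)$ is a unit vector perpendicular
to $y(T)$, and let $|z'(T)|=1$. By \eqref{formula} and \eqref{mono}, both
$|\lambda(T)||y(T)|$ and $|c_2|e^{\Phi(T)}$ are at most $2$. Using
$\sigma\le CN|y|$ and $|g|\le C$, we get $|c_1|\le2/|y(T)|+CN$. It remains to
recall that $|y(T)|\le N$ and $|g(0)|\le D(U)$.
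\end{proof}

\subsection{Construction of the sequence}
Fix $\eta\in(0,1/10)$ with $3\eta<1-1/q$. We choose $R$ large, depending on
$\eta$, and then $N_0$ large, depending on $\eta$, $R$, and $\epsilon$. The
constants $C$ and $c$ do not depend on these parameters. For $j,k\ge0$, set
\[
 N_j=R^jN_0,\qquad\tau_k=N_{3k}^{\eta-1},\qquad\Lambda_k=N_{3k}^\eta,\qquad
 I_k=[T-4\tau_k,T]\subset[T-\delta,T].
\]
We start from $U_0=\bar u$ and obtain $U_{j+1}$ from $U_j$ by
Proposition~\ref{P1}, with $N=N_j$ and a material vector $y_j$. We write
$S_j=S_{U_j}$, denote the entries of matrices by superscripts, and let
$\sigma_j$ and $\Theta_j$ be the functions in the proposition. The hypothesis
\eqref{hyp} holds at every step. Indeed, we may assume that $R>C_0$, the
matrices $\sigma_i\Pi_{y_i}$ are nonnegative, the errors $E$ add up to less
than $1$, and
\[
 \int_0^T\|U_j\|_{C^1}\,dt\le C+C\sum_{i<j}N_i\le\frac{N_j}4 .
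\]

The vectors $y_j$ are chosen in groups of three. The inductive hypothesis is
\begin{equation}\label{induct}
 |S_{3k}|\le\frac1{\tau_k},\qquad|S_{3k}^{23}|\le\Lambda_k\tau_k,\qquad
 |\dot S_{3k}^{23}|\le\Lambda_k\qquad\text{on }I_k .
\end{equation}
It holds for $k=0$, since $S_0$ is diagonal. Assume \eqref{induct}, and
abbreviate
\[
 N=N_{3k},\qquad\tau=\tau_k,\qquad t_0=T-4\tau,\qquad
 \kappa=\Lambda_k\tau^2=N^{3\eta-2}.
\]

\emph{Step 1: The horizontal column.}
Let $z$ be a material vector of $U_{3k}$ for which
$|z(0)|=d(U_{3k})|z(T)|\neq0$. Define the material vectors $g$ and $h$ of
$U_{3k}$ by
\[
 g(T)=e_3,\qquad h(T)=N^{-\eta/2}(\cos\kappa\,e_2\pm\sin\kappa\,e_3).
\]
We choose the sign so that the lines spanned by $h(T)$ and $z(T)$ make an
angle of at least $\kappa$. By \eqref{induct},
\begin{equation}\label{gh}
 |g|\simeq1,\qquad|h|\simeq N^{-\eta/2},\qquad|g\cdot e_2|\le C\kappa,\qquad
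 |h\cdot e_3|\le C\kappa|h|\qquad\text{on }I_k .
\end{equation}
Apply Proposition~\ref{P1} with $y_{3k}=h$ and $t_*=T-3\tau$. By \eqref{mono}
and \eqref{sig1},
\begin{equation}\label{H1}
 |y_{3k}|\le CN^{-\eta/2},\qquad\sigma_{3k}\le CN^{1-\eta/2}
 \qquad\text{on }[0,T].
\end{equation}
With $\Phi(t)=\int_0^t\sigma_{3k}\,ds$, we infer from \eqref{sig2} that
\begin{equation}\label{H2}
 \Phi(T)-\Phi(t_0)\ge cN^{\eta/2},\qquad
 \sigma_{3k}\le C/\tau\quad\text{on }[T-2\tau,T].
\end{equation}

\emph{Step 2: The vertical column.}
Normalize $z$ so that $z=c_1h+g$. The choice of the sign in Step~1 gives
$|z(T)|+|c_1||h(T)|\le C/\kappa$. Let $z'$ be the material vector of
$U_{3k+1}$ with $z'(0)=z(0)$. We use \eqref{formula} with $y=h$ and $c_2=1$.
On $[0,t_0]$, the integrand there is at most $CNe^{\Phi(t_0)}$ in absolute
value. On $I_k$, it is at most $C\kappa\sigma_{3k}e^\Phi/|h(T)|$, by
\eqref{gh}. Since $1/\kappa\le N^2$, we obtain
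\[
 z'=e^\Phi g+O\bigl(\kappa e^\Phi+N^2e^{\Phi(t_0)}\bigr)\qquad\text{on }I_k .
\]
Set $y_{3k+1}=\delta_1\tau^{-1}e^{-\Phi(T)}z'$, where $\delta_1\in(0,1)$ is a
small constant. From \eqref{H2}, \eqref{gh}, and \eqref{mono}, we get
\begin{equation}\label{V1}
\begin{aligned}
 |y_{3k+1}|&\le N^{-2}&&\text{on }[0,t_0],&\qquad
 |y_{3k+1}|&\le C\delta_1/\tau&&\text{on }I_k,\\
 |y_{3k+1}\cdot e_2|&\le C\kappa/\tau&&\text{on }[0,T],&
 |y_{3k+1}|&\ge c\delta_1/\tau&&\text{on }[T-2\tau,T].
\end{aligned}
\end{equation}
In addition,
\begin{equation}\label{V2}
 |y_{3k+1}(0)|\le\tau^{-1}|z(0)|\le N^3d(U_{3k}).
\end{equation}
Fix $\delta_1$ so that $\int_0^T|y_{3k+1}|\,dt\le\delta$, and apply
Proposition~\ref{P1} with $t_*=T-\tau$. By \eqref{sig2} and \eqref{V1},
\begin{equation}\label{V3}
 \int_{T-2\tau}^{T-\tau}\sigma_{3k+1}\,dt\ge cN,\qquad
 \sigma_{3k+1}\le C/\tau\quad\text{on }I'=[T-\tau/2,T].
\end{equation}

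\emph{Step 3: The correcting column.}
If $\dot y=Sy$ and $\hat y=y/|y|$, then
$\Pi_y^{23}=-(\hat y\cdot e_2)(\hat y\cdot e_3)$ and
\begin{equation}\label{Pi}
 \frac d{dt}\Pi_y^{23}=-S^{23}+(\tr S-2\hat y\cdot S\hat y)\,\Pi_y^{23}.
\end{equation}
By \eqref{gh} and \eqref{V1}, we have
\begin{equation}\label{tilt}
 |\Pi_{y_{3k}}^{23}|+|\Pi_{y_{3k+1}}^{23}|\le C\kappa
 \qquad\text{on }[T-2\tau,T].
\end{equation}
We claim that
\begin{equation}\label{middle}
 |S_j|\le C/\tau,\qquad|S_j^{23}|\le C\kappa/\tau,\qquad
 |\dot S_j^{23}|\le C\kappa/\tau^2\qquad\text{on }I'
\end{equation}
for $j=3k,3k+1,3k+2$. For $j=3k$, this is \eqref{induct}. Suppose that it holds
for some $j\in\{3k,3k+1\}$. On $I'$, we have $\sigma_j+|y_j|\le C/\tau$. Hence,
$|\dot\sigma_j|\le C/\tau^2$ by \eqref{sig1}, and
$|\frac d{dt}\Pi_{y_j}^{23}|\le C\kappa/\tau$ by \eqref{Pi}. Together with
\eqref{tilt}, this gives \eqref{middle} for $j+1$.

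Let $s=S_{3k+2}^{23}(T)$. If $s=0$, set $U_{3k+3}=U_{3k+2}$ and $y_{3k+2}=0$.
Otherwise, apply Proposition~\ref{P1} with $t_*=T$ and
\[
 y_{3k+2}(T)=\frac{\sqrt2\,|s|}{\nu_*(N_{3k+2})}\,\bigl(e_2+(\sgn s)e_3\bigr).
\]
Since $\nu_*(N_{3k+2})\ge cN_{3k+2}$ and $|s|\le C\kappa/\tau=CN^{2\eta-1}$, we
have
\begin{equation}\label{K1}
 |y_{3k+2}|\le N_{3k+2}^{-1},\qquad\sigma_{3k+2}\le C\kappa/\tau
 \qquad\text{on }[0,T].
\end{equation}
By \eqref{sig1} and \eqref{Pi}, the bounds \eqref{middle} persist for
$j=3k+3$. At the time $T$, we have
$\sigma_{3k+2}\Pi^{23}_{y_{3k+2}}=-s$, so $|S_{3k+3}^{23}(T)|\le e^{-N}$.
For large $R$, the interval $I_{k+1}$ lies in $I'$, and on it
\[
 |S_{3k+3}|\le\frac C{\tau_k},\qquad
 |\dot S_{3k+3}^{23}|\le C\Lambda_k,\qquad
 |S_{3k+3}^{23}|\le C\Lambda_k\tau_{k+1}+e^{-N}.
\]
As $\Lambda_{k+1}=R^{3\eta}\Lambda_k$ and $\tau_k=R^{3(1-\eta)}\tau_{k+1}$,
this gives \eqref{induct} for $k+1$ when $R$ is large. The construction is
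complete.

\subsection{The columns at earlier times}
The next lemma shows that the columns start out exponentially small and that
the horizontal ones are active only briefly.

\begin{lemma}\label{L5}
There is $\gamma\in(0,1)$, independent of $N_0$, such that
$|y_j(0)|\le e^{-\gamma N_j}$ for $j\ge4$. Moreover, with a constant $C_R$
depending on $R$,
\begin{equation}\label{integral}
 \int_0^T|y_j\cdot e_2|\,dt\le C_RN_j^{3\eta-1},\qquad j\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $k\ge1$. By \eqref{liouville} and \eqref{V3} for the preceding group,
$d(U_{3k})\le Ce^{-cN_{3k-3}}$. Thus, \eqref{V2} gives the first assertion for
$j=3k+1$. Next, \eqref{Dbound}, \eqref{V2}, and \eqref{V3} imply
\[
 D(U_{3k+2})\le CN_{3k+1}^5d(U_{3k})+Ce^{-cN_{3k}},\qquad
 D(U_{3k+3})\le CN_{3k+2}^2D(U_{3k+2}).
\]
Since $|y_j(0)|\le N_jD(U_j)$, the assertion follows for $j=3k+2$ and
$j=3k+3$, with $\gamma=cR^{-6}$.

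Now let $k\ge0$, and let $N$, $\tau$, and $\kappa$ belong to the $k$-th group.
For $j=3k+1$ and $j=3k+2$, the bound \eqref{integral} follows from \eqref{V1}
and \eqref{K1}. Consider $y=y_{3k+3}$ and $S=S_{3k+3}$. By \eqref{induct},
\eqref{tilt}, \eqref{sig1}, \eqref{K1}, and \eqref{V3},
\[
 \int_{T-2\tau}^T|S^{23}|\,dt\le CRN\kappa,\qquad
 \int_{T-2\tau}^TS^{22}\,dt\ge cN ,
\]
where we also used $\Pi_{y_{3k+1}}^{22}\ge1/2$ on this interval. In addition,
$S^{22},S^{33}\ge-M$, $|y|\le1$, and $|y(T)\cdot e_3|\le\kappa$. We solve the
equations for the two components of $y$ backward from $T$, treating the terms
with $S^{23}$ as sources. This gives
\[
 |y(T-2\tau)|\le e^{-cN}+C\kappa+CRN\kappa\le CRN^{3\eta-1}.
\]
By \eqref{mono}, we conclude that $\int_0^T|y|\,dt\le2\tau+CRN^{3\eta-1}$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{T1}]
Fix $T'<T$. By \eqref{H1}, \eqref{V1}, and \eqref{K1}, we have
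$\sigma_j\le CN_j^{1-\eta/2}$ on $[0,T']$ for all but finitely many $j$. Hence,
$\int_0^{T'}|S_j|\,dt=o(N_j)$ as $j\to\infty$. Lemma~\ref{L5} then gives
$|y_j|\le e^{-\gamma N_j/2}$ on $[0,T']$ for large $j$. For such $j$,
Proposition~\ref{P1}(c) yields
\[
 \|U_{j+1}-U_j\|_{C^1}\le e^{-\gamma N_j/3},\qquad
 \|U_{j+1}-U_j\|_{C^2}\le Ce^{C_0N_j}\qquad\text{on }[0,T'].
\]
Let $\alpha=\gamma/(6C_0)$. By interpolation, $U_j$ converges in
$C([0,T'];C^{1,\alpha})$. It also converges in $C([0,T];H^1)$. The limit $u$
solves \eqref{euler} on $[0,T)$, with the boundary condition. If $N_0$ is
large, then (i) and the bound $\|u-\bar u\|_{H^1}\le\epsilon/2$ follow from
Proposition~\ref{P1}(c).

Let $\omega_\hor^{(j)}$ be the horizontal part of $\curl(U_{j+1}-U_j)$. Since
$y_j\in\PP$, Proposition~\ref{P1}(b), \eqref{H1}, \eqref{V1}, and \eqref{K1}
give
\begin{equation}\label{horizontal}
 \|\omega_\hor^{(j)}(t)\|_{L^\infty}\le|y_j(t)\cdot e_2|+e^{-N_j}
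 \le CN_j^{-\eta/2},\qquad t\in[0,T].
\end{equation}
The series $\sum_j\omega_\hor^{(j)}$ thus converges uniformly up to $t=T$, and
its sum is at most $\epsilon/2$ for large $N_0$. This proves (ii).

Since $R>C_0$, the functions $\Theta_j$ have disjoint supports. Using (ii), we
obtain
\[
 \|\omega_3(t)\|_{L^\infty}=\sup_k|y_{3k+1}(t)|+O(1).
\]
By \eqref{V1}, we have $|y_{3k+1}(t)|\le C/(T-t)$ for all $k$ and $t<T$. If
$T-2\tau_k\le t\le T-2\tau_{k+1}$, then
$|y_{3k+1}(t)|\ge c/\tau_k\ge cR^{-3}/(T-t)$. This proves (iii).

Finally, let $\Omega_t=\RR^3$. We bound the Littlewood--Paley blocks of
$\omega_\hor^{(j)}$ with frequency below $e^{(C_0+1)N_j}$ by
\eqref{horizontal}, and the others by using
$\|\omega_\hor^{(j)}\|_{C^1}\le Ce^{C_0N_j}$. This gives
\[
 \|\omega_\hor^{(j)}\|_{B^0_{\infty,q}}
 \le CN_j^{1/q}\bigl(|y_j\cdot e_2|+e^{-N_j}\bigr).
\]
For $j\ge1$, the time integral of the right side is at most
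$C_RN_j^{1/q+3\eta-1}$, by \eqref{integral}. The exponent is negative, so
summing over $j$ proves (iv).
\end{proof}

\end{document}
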